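\documentclass[12pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Dp}{\mathrm{D}'}
\newcommand{\Dd}{\mathrm{D}''}
\newcommand{\gL}{g_{L^2}}
\newcommand{\gs}{g_{\mathrm{sf}}}
\newcommand{\bw}{{\bar w}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\md}{\mathrm{mod}}
\newcommand{\app}{\mathrm{app}}
\newcommand{\fc}{\mathfrak{c}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}
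\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[The Leading Correction to the Semiflat Metric]{The Leading Correction to the Semiflat Metric on Moduli Spaces of Rank Two Irregular Higgs Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare Hitchin's metric with the semiflat metric on the moduli space of rank two irregular Higgs bundles over any compact Riemann surface, with no restriction to equal weights at weakly parabolic points. Let $M$ be the length of the shortest saddle connection. We prove that the difference is $O(M^{-1/2}\e^{-4M})$, uniformly on the regular locus, and that this rate is optimal. Up to an error $O(\e^{-(8-\epsilon)M})$, the difference is the complex Hessian of a sum of Bessel functions over saddle connections, of the form predicted by Gaiotto, Moore and Neitzke.
\end{abstract}

\maketitle

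\section{Introduction}

A moduli space $\M$ of Higgs bundles carries Hitchin's hyperk\"ahler metric $\gL$ \cite{Hit,BB}, which is defined by solving a nonlinear equation. The locus $\M'$ of smooth spectral curves also carries the semiflat metric $\gs$ \cite{Freed}, which is computed from periods. Gaiotto, Moore and Neitzke \cite{GMN1,GMN2} conjectured a formula for the difference. In rank two it predicts that $\gL-\gs$ decays like $\e^{-4M}$, where $M$ is the length of the shortest saddle connection of $q=-\det\varphi$. It also predicts that the leading term is a sum of Bessel functions.

For Higgs fields without poles, polynomial decay along rays was proved in \cite{MSWW2}. Dumas and Neitzke \cite{DN} obtained the rate $\e^{-(2-\epsilon)M}$ on the Hitchin section, and exponential decay in all directions is due to Fredrickson \cite{Fre} and Mochizuki \cite{Moc23}. The best rates known to us are those of \cite{Moc24}: $\e^{-(2-\epsilon)M}$ along every ray, and $\e^{-(4-\epsilon)M}$ if the Higgs bundle has a symmetric pairing. There the general case is reduced to the decay of an auxiliary Hermitian product, which is left open. For parabolic Higgs bundles, \cite{FMSW} proves exponential decay along rays, with the predicted rate on the strongly parabolic four-punctured sphere. Holdt \cite{Holdt} studies weakly parabolic rays by twistor methods.

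Irregular Higgs bundles over $\mathbb{C}P^1$ were treated by Chen and Li \cite[Th.~1.1]{CL}. Along certain curves in $\M$, with parameter $t$, they showed that the difference decays faster than any power of $t$, assuming that the two weights at each weakly parabolic point are equal. Their rate is exponential only when there are no such points. For seven four-dimensional families, Cao \cite[Th.~1.3]{Cao} allows all weights and obtains estimates on the whole end. These are exponential, with unspecified constants, in five families. In the two families with parabolic points they are $O(|t|^{-1/10})$, where $t$ is the coordinate on the Hitchin base.

We prove the predicted rate in all these rank two settings, and we find the leading term. From now on the Riemann surface is arbitrary, and the poles may be twisted or untwisted irregular, weakly or strongly parabolic, or absent. A weakly parabolic point is surrounded by a saddle connection of fixed length, which must not be counted in $M$. The precise definition of $M$ is in Section~\ref{flat_subsec}.

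\begin{theorem}\label{Main_thm}
There are constants $c,M_0$ such that, at every point of $\M'$ with $M\geqslant M_0$ and for every tangent vector $v$,
\[|\gL(v)-\gs(v)|\leqslant c\,M^{-1/2}\e^{-4M}\,\gs(v).\]
\end{theorem}

A saddle connection gives one, two or four \emph{charges} $\gamma$, according to the number of its ends that are parabolic. Each charge has a period $w_\gamma\in\mathbb{C}$ and an angle $\theta_\gamma$, defined in Section~\ref{charge_subsec}. For a saddle connection between two zeros, $|w_\gamma|$ is its length, and $-\e^{\ii\theta_\gamma}$ is the holonomy of the spectral line bundle around its closed lift. Let $\Gamma_\kappa$ be the set of charges of saddle connections of length at most $\kappa M$. With $K_0$ the modified Bessel function, put
\[\mathcal{K}_\gamma=-\frac{1}{\pi}K_0(4|w_\gamma|)\cos\theta_\gamma .\]

\begin{theorem}\label{Lead_thm}
Let $1<\kappa<2$. There are constants $c_\kappa,M_\kappa$ such that, at every point of $\M'$ with $M\geqslant M_\kappa$ and for every tangent vector $v$,
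\[\Big|\gL(v)-\gs(v)-\sum_{\gamma\in\Gamma_\kappa}\partial\bar\partial\mathcal{K}_\gamma(v,\bar v)\Big|\leqslant c_\kappa\,\e^{-4\kappa M}\,\gs(v).\]
\end{theorem}

Here $g(v)$ is the squared norm of $v$, and $\partial\bar\partial\mathcal{K}(v,\bar v)=\partial_t\partial_{\bar t}\mathcal{K}$ along a holomorphic curve with velocity $v$. Apart from $\kappa$, the constants depend only on the genus, the number of poles counted with multiplicity, and the weights and residues at the parabolic points. The Hessian is written out in \eqref{Q_eq}. It shows that the rate in Theorem~\ref{Main_thm} cannot be improved (Section~\ref{opt_subsec}). In the setting of \cite{CL} we obtain the following.

\begin{corollary}\label{Curve_cor}
Let the base be $\mathbb{C}P^1$, with arbitrary weights at the weakly parabolic points. Along the generic curves of \cite[Sec.~3.2]{CL},
\[|\gL-\gs|\leqslant c\,\e^{-c't^\sigma}\gs\]
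for large $t$, with the explicit $\sigma>0$ of Section~\ref{opt_subsec}. If $\M$ has real dimension four, this holds on the whole end with $|t|^{1/2}$ in place of $t^\sigma$, where $t\in\mathbb{C}$ is the coordinate on the Hitchin base.
\end{corollary}

We do not prove the full conjecture of \cite{GMN1,GMN2}, which also describes the terms of order $\e^{-8M}$ and beyond.

The proof works at one point of $\M'$ at a time, in the flat metric $|q|$. It has three steps.
\begin{itemize}
\item Away from the cone points, the harmonic metric differs from the decoupled one by a solution of $\Delta B=16B$, up to higher order terms. We show that $B$ is a superposition of Bessel waves emitted by the cone points.
\item We obtain the same description of the harmonic representative of a tangent vector.
\item An exact formula expresses $\gL-\gs$ through a quadratic current. Only pairs of distinct waves contribute to it, and such a pair corresponds to a saddle connection.
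\end{itemize}
Several ingredients come from earlier work. The form $\eta$ of Section~\ref{eta_subsec}, the local harmonic forms of Lemma~\ref{Rep_lem} and the cubic residue term are Mochizuki's \cite{Moc23,Moc24}, and his harmonic forms develop the holomorphic flow of \cite{DN}. The barrier arguments follow \cite{DN}. The model near a weakly parabolic point is that of \cite{CL}. Cao \cite{Cao} also uses the vanishing of $\eta$ on that model, and a Poincar\'e inequality for odd functions. The new points are the estimate of $\eta$ through its periods, which answers the question in \cite{Moc24}, the far field of the weakly parabolic model, and the summation over saddle connections.

Section 2 sets up the two metrics and the flat geometry. Section 3 contains the basic decay estimates and the model solutions. Sections 4 and 5 carry out the first two steps above. In Section 6 we carry out the third and prove the results.

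\section{Preliminaries}

\subsection{Irregular Higgs bundles}
Let $C$ be a compact Riemann surface and $D=\sum_{x\in S}m_x\{x\}$ an effective divisor, possibly zero. We follow \cite[Sec.~2]{CL}, with $C$ in place of $\mathbb{C}P^1$. Thus $\M$ parametrizes stable $\mathrm{SL}(2,\mathbb{C})$-Higgs bundles $(E,\varphi)$ of parabolic degree zero with poles along $D$. The determinant, the polar parts and the weights are fixed, and we assume $\dim\M>0$.

The set $S$ consists of the untwisted and twisted irregular points $I=I_u\cup I_t$, where $m_x\geqslant2$, and the weakly and strongly parabolic points $P=P_w\cup P_s$, where $m_x=1$. The weights at $x$ are $\alpha_x$ and $1-\alpha_x$, with $0<\alpha_x\leqslant1/2$. As in \cite{CL}, $\alpha_x<1/2$ on $P_s$ and $\alpha_x=1/4$ on $I_t$. At $x\in P_w$ the residue has eigenvalues $\pm\rho_x\neq0$. On the regular locus $\M'$, the differential $q=-\det\varphi$ has only simple zeros. Its poles have order $2m_x$ on $I_u\cup P_w$ and $2m_x-1$ on $I_t\cup P_s$.

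Fix a point of $\M'$. Let $\Sigma\to C$ be the smooth compact double cover on which $q=\lambda^2$. We call an object on $\Sigma$ \emph{odd} if the involution changes its sign. We write $w$ for a local primitive of $\lambda$, and
\[\varphi=N\,\dd w,\qquad N^2=1 .\]
Both $N$ and $\dd w$ are odd. A trace-free endomorphism splits as $X=\frac12\tr(NX)N+X^\perp$. The \emph{off-diagonal} part $X^\perp$ anticommutes with $N$. For off-diagonal $X,X'$ we have $\tr(NXX')=-\tr(NX'X)$.

We use the following known facts.
\begin{enumerate}[label=(H\arabic*)]
\item There is a metric $h$ adapted to the parabolic structure with $F_h+[\varphi,\varphi^*]=0$ \cite{Hit,Sim90,BB,Moc21}.
\item There is a flat metric $h_\infty$ on the complement of the zeros and poles, with orthogonal eigenlines and $\det h_\infty=\det h$. It is the pushforward of the flat metric on the parabolic spectral line bundle. Near a zero, respectively a point of $P_s$, there are a coordinate and a holomorphic frame in which
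\begin{equation}\label{Normal_eq}
\varphi=\begin{pmatrix}0&1\\ z^{\pm1}&0\end{pmatrix}\dd z,\qquad h_\infty=\diag(|z|^{1/2},|z|^{-1/2}),\ \text{resp. }\diag(|z|^{1/2},|z|^{3/2}).
\end{equation}
See \cite{MSWW1,FMSW} and \cite[Secs.~3.3--3.4]{CL}.
\item Near $x\in S$, the metric $h$ is mutually bounded with a flat metric $k$. Here $k=h_\infty$ for $x\in I\cup P_w$, and $k=\diag(|z|^{2\alpha_x},|z|^{2-2\alpha_x})$ in the frame \eqref{Normal_eq} for $x\in P_s$. These are the norm estimates of \cite{Sim90,BB,Moc11}.
\end{enumerate}
By (H3), $N$ is bounded near $I\cup P_w$ and $\varphi$ is in $L^2$ near $P_s$. Let $\nabla_\infty$ be the Chern connection of $h_\infty$. Derivatives of sections are taken with $\nabla_\infty$ unless $h$ is indicated.

In the frame \eqref{Normal_eq} put $\Theta=\diag(1,-1)$. It is an $h_\infty$-Hermitian involution which is parallel and anticommutes with $N$. The counterclockwise monodromy of $\nabla_\infty$ around the point is $-\ii\Theta$.

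\subsection{The two metrics}
On $\mathfrak{sl}(E)$ put $\Dd=\bar\partial+\mathrm{ad}\,\varphi$ and $\Dp=\partial_h+\mathrm{ad}\,\varphi^*$. These operators square to zero and anticommute. For a one-form $s=s_w\dd w+s_\bw\dd\bw$ let
\[\|s\|^2=\int_C\big(|s_w|_h^2+|s_\bw|_h^2\big)\,\dd A,\qquad |X|_h^2=\tr(XX^*),\qquad \dd A=\tfrac{\ii}{2}\dd w\wedge\dd\bw .\]
The K\"ahler identities give $\|\Dp u\|=\|\Dd u\|$ for sections $u$ with compact support in $C\setminus S$. Let $\mathcal{E}$ be the $L^2$ closure of the space of such $\Dd u$.

\begin{lemma}\label{Cut_lem}
Let $u$ be smooth on $C\setminus S$. Suppose that near each point of $S$ it is a sum $u'+u''$, with $u'$ bounded and $u''/z\in L^2$. If one of $\Dp u,\Dd u$ is in $L^2$, then both are, and they are the $L^2$ limits of $\Dp u_n,\Dd u_n$ for compactly supported $u_n$.
\end{lemma}
\begin{proof}
Take $u_n=\phi_nu$, where the $\phi_n$ are logarithmic cutoffs with $|\dd\phi_n|\leqslant1/|z|$ and $\|\dd\phi_n\|\to0$. Then $\|u\,\dd\phi_n\|\to0$. Apply the identity $\|\Dp\cdot\|=\|\Dd\cdot\|$ to $u_n-u_m$.
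\end{proof}

A tangent vector $v$ is represented by a $\Dd$-closed $L^2$ form. Its projection $s$ to $\mathcal{E}^\perp$ is \emph{harmonic}, meaning that $s\in L^2$ and
\begin{equation}\label{Harm_eq}
\partial_\bw s_w=[N,s_\bw],\qquad \mathcal{P}(s):=\partial_{h,w}s_\bw-[N^*,s_w]=0 .
\end{equation}
These equations say $\Dd s=0$ and $\Dp s=0$. The Hitchin metric is $\gL(v)=\|s\|^2$. By Lemma~\ref{Cut_lem}, $s$ is the Coulomb representative of \cite[Sec.~6]{CL}, whose gauge parameter is bounded. Our normalization of both metrics differs from that of \cite{CL} by the same constant.

Let $\mu=\nu+\tau$ be an odd harmonic form on $\Sigma$, with $\nu$ holomorphic and $\tau$ antiholomorphic. Near each branch point let $F$ and $G$ be the odd primitives of $\nu$ and $\tau$. Let $\chi_*$ be a cutoff function supported in small discs about the zeros and $P_s$, equal to $1$ near these points. Put
\begin{equation}\label{vmu_eq}
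v_\mu=\mu N+\Dd\big(\chi_*(\tfrac12\nu_w\Theta-GN)\big).
\end{equation}
Where $\chi_*=1$, this deformation only changes the lower left entry of $\varphi$ in \eqref{Normal_eq}. The vector $v_\nu$ is horizontal: it changes $\lambda$ by $\nu$ and preserves the holonomy of $\nabla_\infty$. The vector $v_\tau$ is vertical, and changes $\nabla_\infty$ by $(\tau-\bar\tau)N$. The map $\mu\mapsto v_\mu$ is a complex linear isomorphism onto the tangent space, and
\[\gs(v_\mu)=\|\mu\|^2=\int_\Sigma\big(|\nu_w|^2+|\tau_\bw|^2\big)\,\dd A .\]
See \cite[Prop.~2.14]{Fre}, \cite{Moc23} and \cite[Sec.~6]{CL}. We write $\langle\cdot,\cdot\rangle$ for the Hermitian product, linear in the first variable.

Define
\begin{gather*}
Js=s_\bw^*\,\dd w-s_w^*\,\dd\bw,\qquad \Omega(s,s')=\frac{\ii}{2}\int_C\tr(s\wedge s'),\\
\nu(s)=\tfrac12\tr(Ns_w)\,\dd w,\qquad \tau(s)=\tfrac12\tr(N^*s_\bw)\,\dd\bw .
\end{gather*}
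The map $J$ preserves \eqref{Harm_eq}, and
\[\|s\|^2=\Omega(Js,s),\qquad \nu(Js)=\overline{\tau(s)},\qquad \tau(Js)=-\overline{\nu(s)} .\]
On $\Dd$-closed forms, $\Omega$ depends only on the classes modulo $\mathcal{E}$.

\begin{lemma}\label{Symp_lem}
If $s$ is harmonic, then $\nu(s)$ is holomorphic and $\tau(s)$ is antiholomorphic on $\Sigma$. Moreover,
\[\Omega(v_\tau,s)=\frac{\ii}{2}\int_\Sigma\tau\wedge\nu(s),\qquad \Omega(v_\mu,v_{\mu'})=\frac{\ii}{2}\int_\Sigma\mu\wedge\mu' .\]
\end{lemma}
\begin{proof}
By \eqref{Harm_eq}, $2\lambda\nu(s)=\tr(\varphi\,s^{1,0})$ is a holomorphic quadratic differential on $C\setminus S$. Near $P_s$ it is integrable, so its poles there are at most simple. Near the other poles $\nu(s)$ is in $L^2$. Hence $\nu(s)$ is holomorphic on $\Sigma$. Applying this to $Js$ gives the claim for $\tau(s)$.

Since $v_\tau=(\tau-\bar\partial(\chi_*G))N$, the first formula follows from Stokes' theorem. It also holds for $s=v_{\mu'}$, with $\nu(s)=\nu'$. Finally, the $(0,1)$-part of $v_\nu$ is a multiple of $\Theta$, and the $(1,0)$-part of $v_{\nu'}$ anticommutes with $\Theta$. So $\Omega(v_\nu,v_{\nu'})=0$.
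\end{proof}

\subsection{Flat geometry}\label{flat_subsec}
In the metric $|q|$, the zeros are cone points of angle $3\pi$, the points of $P_s$ are cone points of angle $\pi$, and the other poles are at infinity. Each $x\in P_w$ is the end of a maximal half-infinite cylinder of circumference $2\pi|\rho_x|$.

\begin{definition}
Suppose that each of these cylinders is bounded by a single saddle connection from a zero to itself, and that these zeros are distinct. Remove each cylinder, and glue its boundary to itself by the reflection fixing the zero. The zero becomes a regular point. The opposite point becomes a cone point of angle $\pi$, which we call \emph{folded}. Let $\widehat C$ be the resulting complete flat surface, and let $M$ be the length of its shortest saddle connection. If the supposition fails, put $M=0$.
\end{definition}

If $P_w=\varnothing$, then $M$ is just the length of the shortest saddle connection of $q$. From now on $M$ is large, and $c$ denotes constants with the dependence stated in the introduction. Let $r$ be the distance to the set of cone points of $\widehat C$. A \emph{segment} $a$ is a geodesic that starts at a cone point and meets no cone point afterwards. Its length is $|a|$.

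\begin{lemma}\label{Flat_lem}
\begin{enumerate}[label=(\roman*)]
\item A path between cone points whose developed endpoints differ has length at least $M$. In particular, two distinct segments with the same endpoint have total length at least $M$.
\item The set $\{r<M/2\}$ is a disjoint union of embedded cones. The Euclidean disc of radius $\min(r(x),M/2)$ about a point $x$ is embedded. The area of $\{r\leqslant R\}$ is at most $cR^2$.
\item At most $c$ segments of length $\leqslant3M$ end at a given point, and at most $c$ saddle connections have length $\leqslant3M$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The exponential map at a cone point is a local isometry on the disc of radius $M$ in the tangent cone. A shorter path lifts to this disc and must end at the apex.

(ii) The first claim follows from (i). If the Euclidean disc were not embedded, there would be a closed geodesic shorter than $M$. Moving it sideways would produce a saddle connection shorter than $M$. The last claim holds because the number of cone points is bounded.

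(iii) Consider the geodesics of length $\leqslant3M$ from a given point to cone points, with directions in a sector of angle $1/10$. Let $a$ be a shortest one and $b$ another. Their far ends are joined by a path of length less than $|b|-|a|+M/2$, so $|b|\geqslant|a|+M/2$ by (i). Removing $a$ splits the sector in two, and we repeat the argument in each part. After seven rounds nothing is left.
\end{proof}

Fix a constant $r_0\geqslant10+10\pi\max_{x\in P_w}|\rho_x|$. The region $\{r\geqslant r_0\}$ is common to $C$ and $\widehat C$. On $C$, sets such as $\{r\leqslant R\}$ are understood to contain the cylinders. For $r_0\leqslant R<M/2$, the components of this set are discs, and so are their preimages in $\Sigma$.

We fix three smooth functions of $r$ with uniformly bounded derivatives.
\begin{itemize}
\item $\chi$ equals $1$ for $r\leqslant M/2-2$ and $0$ for $r\geqslant M/2-1$.
\item $\chi_{\mathrm{in}}$ equals $0$ for $r\leqslant r_0$ and $1$ for $r\geqslant r_0+1$.
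\item $\varrho\leqslant r$ is nondecreasing, equals $r$ for $r\leqslant M/2-2$, and is constant for $r\geqslant M/2-1$.
\end{itemize}

We write $X\lesssim\delta$, or $X=\tO(\delta)$, if $|X|\leqslant c_\epsilon\e^{\epsilon M}\delta$ for every $\epsilon>0$. On $\{r_0\leqslant r\leqslant3M\}$, the quantities we estimate have derivatives of all orders $\lesssim1$. By interpolation on unit discs, an exponential bound $\lesssim\delta$ for such a quantity holds for its derivatives too. We use this without comment.

An odd function on a circle $\{r=R\}$, $r_0\leqslant R<M/2$, is bounded by the integral of its differential over the circle. Let $\xi$ be an odd harmonic form on $\Sigma$, and $F^\xi$ its odd primitive on $\{r<M/2\}$. By Lemma~\ref{Flat_lem}(ii), $\xi$ and its derivatives are bounded by $c\|\xi\|$ on $\{r\geqslant r_0\}$. Hence the closed form
\[\xi^\circ=\xi-\dd(\chi F^\xi)\]
satisfies $\|\xi^\circ\|\lesssim\|\xi\|$. It is supported in $\{r\geqslant M/2-2\}$.

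\subsection{Sources and charges}\label{charge_subsec}
Develop a neighbourhood of a cone point $p$ of $\widehat C$ so that $p$ is at $w=0$. The \emph{sources} of $p$ are the following pairs $(w_j,\Theta_j)$, each consisting of a point and a parallel off-diagonal Hermitian involution.
\begin{itemize}
\item A zero has one source, $(0,\Theta)$.
\item A point $x\in P_s$ has two sources, $(0,\Theta\,\e^{\pm2\pi\ii\alpha_xN})$.
\item The folded point of $x\in P_w$ has two sources, $(\pm w_0,\Theta_\pm)$, where $w_0=\pi\ii\rho_x$.
\end{itemize}
In the last case the double cover of the cone is the $w$-plane. The boundary of the cylinder appears as the two sides of the slit $[-w_0,w_0]$, and the zero appears at both ends of the slit. We define $\Theta_\pm$ by parallel transport of $\Theta$ from $\pm w_0$. The monodromy $W$ of $\nabla_\infty$ around the cone exchanges the eigenlines and has determinant $1$. So $W^2=-1$, and $\Theta_\pm$ are single valued on the slit plane.

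A \emph{charge} $\gamma$ is a saddle connection of $\widehat C$ together with a source at each end. We only use saddle connections that stay at distance more than $r_0$ from the cone points, apart from their ends. Orient the saddle connection, develop along it, and transport the two sources $(w_1,\Theta_1)$, $(w_2,\Theta_2)$ to its midpoint. Define
\[w_\gamma=w_2-w_1,\qquad \Theta_1\Theta_2=\e^{\ii\theta_\gamma N}.\]
The charge determines a path between two branch points of $\Sigma$, again called $\gamma$, with $\int_\gamma\lambda=w_\gamma$. Changing the orientation or the sheet changes the signs of $w_\gamma$ and $\theta_\gamma$, and we count each charge once. Both $w_\gamma$ and $\theta_\gamma$ extend smoothly to nearby points of $\M'$.

For a segment $a$ with $|a|\geqslant r_0$, transport the sources of its origin along $a$. The associated \emph{wave} is
\[B_a=\frac1\pi\sum_jK_0(4|w-w_j|)\,\Theta_j .\]
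It solves $\Delta B_a=16B_a$, where $\Delta=4\partial_w\partial_\bw$. For two solutions $X,X'$ of this equation, the form
\[\omega(X,X')=\tr(\partial_wX\cdot X')\,\dd w+\tr(X\cdot\partial_\bw X')\,\dd\bw\]
is closed. We use the same notation, without traces, for functions. Since $K_0(t)\sim-\log t$ at $0$,
\begin{equation}\label{Circ_eq}
\omega(X,X')+\omega(X',X)=\dd\tr(XX'),\qquad \oint_{w_1}\omega\big(K_0(4|w-w_1|)\Theta_1,X'\big)=-\pi\ii\tr\big(\Theta_1X'(w_1)\big).
\end{equation}

\section{Model Solutions}

\subsection{Decay away from the cone points}
Put $Y=N^*-N$, and define $u\geqslant0$ by $|N|_h^2=2\cosh2u$. Then $|Y|_h^2=8\sinh^2u$.

\begin{lemma}\label{Decay_lem}
At the centre of an immersed Euclidean disc of radius $R\geqslant3$, we have $|\nabla_h^jY|_h\leqslant c_jR^{1/2}\e^{-4R}$, with absolute constants $c_j$.
\end{lemma}
\begin{proof}
Put $y=|N|_h^2$. Hitchin's equation gives
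\[\partial_w\partial_\bw y=|\partial_{h,w}N|^2+|[N,N^*]|^2=|\partial_{h,w}N|^2+8\sinh^22u .\]
Since $\tr(N\partial_hN)=0$, the endomorphism $\partial_{h,w}N$ is orthogonal to $N^*$. The component of $N$ orthogonal to $N^*$ has squared norm $y-4/y$. Therefore $|\partial_wy|^2\leqslant(y-4/y)|\partial_{h,w}N|^2$, that is, $|\partial_{h,w}N|^2\geqslant8\cosh2u\,|\partial_wu|^2$ where $u>0$. It follows that $\Delta u\geqslant8\sinh2u$ where $u>0$.

Comparison with $\log(2/(1-|w|^2))$ on unit discs bounds $u$ on the disc of radius $R-1$. Comparison with the Bessel function $I_0(4|w|)$ then gives $u\leqslant cR^{1/2}\e^{-4R}$ near the centre. There $\varphi$ and $F_h$ are bounded, so in a suitable gauge the solution is bounded with all its derivatives. Finally $\Dd N=0$ and $\Dp N^*=0$, so $Y$ solves the linear elliptic equation $\Dp\Dd Y=0$. Interior estimates finish the proof.
\end{proof}

\subsection{The diagonal part}\label{eta_subsec}
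Write $h=h_\infty(H\cdot,\cdot)$. Since $\det H=1$,
\[H=\cosh u\;\e^{fN}+B,\qquad H^{-1}=\cosh u\;\e^{-fN}-B .\]
Here $f$ is an odd real function, and $B$ is off-diagonal and $h_\infty$-Hermitian with $B^2=\sinh^2u$. Put $\Psi=\partial_h-\partial_\infty=H^{-1}\partial H=\eta N+\Psi^\perp$. Multiplying out gives
\begin{align}
N^*&=\cosh2u\;N+2\cosh u\;\e^{-fN}NB,\label{Nstar_eq}\\
\Psi^\perp&=\e^{-fN}\big(\cosh u\;\partial B-B\,\partial\cosh u+\cosh u\;\partial f\,NB\big)=-\tfrac12N\partial_hN,\label{Psi_eq}\\
\eta&=\cosh^2u\;\partial f-\tfrac12\tr(NB\,\partial B)=\partial f-\frac{\tr(Y\Psi^\perp)}{4\cosh^2u}.\label{eta_eq}
\end{align}
Hitchin's equation reads
\begin{equation}\label{Hit_eq}
\partial_\bw\Psi_w=[N,N^*],\qquad\text{or equivalently}\qquad \Dd\Psi_w=-\Dp N .
\end{equation}
Take the off-diagonal part of \eqref{Hit_eq}, multiply by $\e^{fN}$, and eliminate $\dd f$ using the first equality in \eqref{eta_eq}. The result is
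\begin{equation}\label{B_eq}
(\Delta-16)B=\mathcal{Q}(B,\eta).
\end{equation}
Here $\mathcal{Q}$ is a smooth function of $\eta_w$ and the $2$-jet of $B$. It is odd in $B$, and $\mathcal{Q}(B,0)$ vanishes to third order at $B=0$. Thus, for bounded arguments and with $|\cdot|_2$ the norm of the $2$-jet,
\begin{equation}\label{Lip_eq}
|\mathcal{Q}(B,\eta)-\mathcal{Q}(B',0)|\leqslant c\,(|B|_2+|B'|_2)^2|B-B'|_2+c\,|\eta|\,|B|_2 .
\end{equation}

\begin{lemma}\label{Hol_lem}
The form $\partial_h-\partial_k$ is in $L^2$ near each point of $S$, and $\eta$ is an odd holomorphic form on $\Sigma$.
\end{lemma}
\begin{proof}
Near $x\in S$ write $h=k(H'\cdot,\cdot)$. By (H3) and \cite[Lem.~3.1]{Sim88},
\[\Delta\tr H'\geqslant c_x^{-1}|\partial_h-\partial_k|^2-c_x|F_h| .\]
The curvature is integrable near $x$. For $x\in P_s$ this is because $\varphi\in L^2$, and otherwise it follows from Lemma~\ref{Decay_lem}. The function $\tr H'$ is bounded. Integrating against cutoffs $\phi(n^{-1}\log|z|)$, whose Laplacians tend to $0$ in $L^1$, proves the first claim.

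By \eqref{Hit_eq}, $\eta$ is holomorphic away from the zeros and poles. In the frame \eqref{Normal_eq}, the connection forms of $h_\infty$ and $k$ are combinations of $1$ and $\Theta$, so they do not contribute to $2\lambda\eta=\tr(\varphi\Psi)$. This quadratic differential is therefore smooth at the zeros and integrable near $P_s$. Near the other poles $\eta\in L^2$. We conclude as in Lemma~\ref{Symp_lem}.
\end{proof}

\begin{lemma}\label{eta_lem}
We have $\|\eta\|\lesssim\e^{-4M}$. On $\{r_0\leqslant r\leqslant3M\}$, the sections $H^{\pm1}$ are uniformly bounded with all their derivatives, and $f\lesssim\e^{-8\varrho}$, $B\lesssim\e^{-4r}$.
\end{lemma}
\begin{proof}
Put $\mathsf{k}=\eta+\bar\eta-\dd f$. By \eqref{Psi_eq}, \eqref{eta_eq} and Lemma~\ref{Decay_lem}, $\mathsf{k}$ and its derivatives are bounded by $cr\e^{-8r}$ on $\{r\geqslant r_0\}$. Near the irregular poles $f$ is bounded and $\dd f\in L^2$. So Stokes' theorem gives, for every odd harmonic $\xi$,
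\begin{equation}\label{Period_eq}
\int_\Sigma\xi\wedge(\eta+\bar\eta)=\int_\Sigma\xi^\circ\wedge\mathsf{k}.
\end{equation}
On the support of $\xi^\circ$, the $L^2$ norm of $\mathsf{k}$ is $\lesssim\e^{-4M}$. Taking $\xi=\bar\eta$ proves the first claim.

Consequently $|\dd f|\leqslant cr\e^{-8r}+\tO(\e^{-4M})$, and likewise for higher derivatives. Since $f$ is odd, this bounds $f$ on the circles $\{r=R\}$ with $R<M/2$. Integration along shortest segments extends the bound to $r\leqslant3M$. The remaining claims follow from \eqref{Nstar_eq}, \eqref{Psi_eq} and Lemma~\ref{Decay_lem}.
\end{proof}

\subsection{The far field of the models}
The \emph{model} of a cone point of $\widehat C$ is a Higgs bundle on $\mathbb{C}P^1$ with a twisted pole at $\infty$. For a zero, a point of $P_s$ and a folded point, its quadratic differential is respectively
\[z\,\dd z^2,\qquad z^{-1}\dd z^2,\qquad (\rho_x^2z^{-2}+z^{-1})\,\dd z^2 .\]
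In the last two cases it has the weights $\alpha_x,1-\alpha_x$ at $0$. The third model is that of \cite[Sec.~3.5.2]{CL}, and its harmonic metric exists by \cite{Har,Moc21}. Its flat surface is obtained by undoing the fold on a complete cone of angle $\pi$. Indeed, that surface is $\mathbb{C}P^1$ with a double pole, a simple zero and a triple pole, and these data with $\rho_x$ determine the differential.

Each component of $\{r<M/2\}$ in $C$ is thus isometric to the corresponding disc in its model. On a disc in $\Sigma$, two flat line bundles with the same weights are isometrically isomorphic. So over this component we can identify $(E,\varphi,h_\infty)$, with its parabolic structure, with the model. We denote by $H^{\md},B^{\md},f^{\md}$ the data of the harmonic metric of the model.

\begin{proposition}\label{Model_prop}
In each model, let $a$ be the shortest segment. Then $\eta^{\md}=0$, and for every $\epsilon>0$,
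\[B^{\md}=B_a+O(\e^{-(12-\epsilon)r})\qquad\text{as }r\to\infty .\]
\end{proposition}
\begin{proof}
The spectral curve is rational, so $\eta^{\md}=0$ by Lemma~\ref{Hol_lem}. As in Lemma~\ref{eta_lem}, $f^{\md}$ and $B^{\md}$ are $O(\e^{-(8-\epsilon)r})$ and $O(\e^{-(4-\epsilon)r})$, with all their derivatives.

In the first two models $H^{\md}=\e^{\psi(4r)\Theta}$, where $\psi''+\psi'/t=\frac12\sinh2\psi$. By \cite{MTW}, for $|\varsigma|<1$ this equation has a solution on $(0,\infty)$ with
\[\psi=-\varsigma\log t+O(1)\ \text{ at }0,\qquad \psi\sim\tfrac2\pi\sin(\pi\varsigma/2)K_0(t)\ \text{ at }\infty .\]
A zero requires $\varsigma=1/3$, and a point of $P_s$ requires $\varsigma=1-4\alpha_x$. The amplitudes are $1/\pi$ and $(2/\pi)\cos2\pi\alpha_x$, as in the definition of $B_a$. Variation of constants gives the error term.

For the third model we compute one monodromy in two ways. Work on the $w$-plane, in a parallel unitary frame with $N=\diag(1,-1)$. Let $b$ and $b_a$ be the $(1,2)$-entries of $B^{\md}$ and $B_a$. For $\zeta\in\mathbb{C}^*$ put $\Phi=w/\zeta+\zeta\bw$ and $g_\zeta=\e^{2\Phi}$, so that $\Delta g_\zeta=16g_\zeta$. Let $|\zeta|=1$, and let $\mathcal{T}$ be the trace of the monodromy around $z=0$ of the flat connection
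\[\nabla_h+\zeta^{-1}\varphi+\zeta\varphi^*=\dd+N\,\dd\Phi+\Psi+\zeta Y\dd\bw .\]

\emph{A large loop.} Take the half circle $|w|=R$, $\Phi\geqslant0$, at whose ends $\Phi=0$. Remove the term $N\dd\Phi$ by conjugating with $\e^{\Phi N}$. By \eqref{Nstar_eq} and \eqref{Psi_eq}, the $(1,2)$-entry of the connection form becomes $\omega(b,g_\zeta)$, up to an exponentially small error. By Lemma~\ref{Decay_lem} this entry grows at most polynomially in $R$, while the other entries are exponentially small. The parallel transport is therefore
\[\begin{pmatrix}1&-\int\omega(b,g_\zeta)\\0&1\end{pmatrix}+o(1).\]
The monodromy is the off-diagonal matrix $W$ times this matrix. On the other half circle $\omega(b,g_\zeta)$ is exponentially small. Hence
\begin{equation}\label{Big_eq}
\mathcal{T}=-W_{21}\lim_{R\to\infty}\oint_{|w|=R}\omega(b,g_\zeta).
\end{equation}

\emph{A loop in the cylinder.} Far down the cylinder, $Y$ and $\Psi$ tend to $0$. So $\mathcal{T}$ is also the trace of the monodromy of $\nabla_\infty+N\dd\Phi$ around the cylinder. Shrink the large loop onto the slit, starting beside $w_0$. It becomes the counterclockwise loop around the zero, followed by a loop around the cylinder. The whole path runs from $w_0$ to $-w_0$, and its first part changes the sheet. On the original sheet the second loop therefore has period $2w_0$. Its $\nabla_\infty$-monodromy is $W(-\ii\Theta_+)^{-1}=\ii W\Theta_+$. Thus
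\[\mathcal{T}=\ii(W\Theta_+)_{22}\,g_\zeta(w_0)+\ii(W\Theta_+)_{11}\,g_\zeta(-w_0).\]
Starting beside $-w_0$ instead shows that the coefficient of $g_\zeta(-w_0)$ is $\ii(W\Theta_-)_{22}$. By \eqref{Circ_eq},
\[\mathcal{T}=\ii W_{21}\sum_\pm(\Theta_\pm)_{12}\,g_\zeta(\pm w_0)=-W_{21}\oint_{|w|=R}\omega(b_a,g_\zeta).\]

\emph{Conclusion.} Put $X=\chi_{\mathrm{in}}(b-b_a)$ and $X'=(\Delta-16)X$, as functions of $x\in\mathbb{R}^2$. The two computations and Stokes' theorem give $\int X'g_\zeta\,\dd A=0$ for $|\zeta|=1$. By \eqref{B_eq}, $X'$ and its derivatives are $O(\e^{-(12-\epsilon)r})$. So the transform $\int X'\e^{p\cdot x}\dd x$ is holomorphic on the tube $\{p\in\mathbb{C}^2:|\re p|<12\}$, and rapidly decreasing in $\im p$.

The smooth conic $p\cdot p=16$ is parametrized by $\e^{p\cdot x}=g_\zeta$, and $|\re p|=2(|\zeta|+|\zeta|^{-1})$. Its intersection with the tube is an annulus containing the unit circle, so the transform vanishes on all of it. The quotient of the transform by $p\cdot p-16$ is thus holomorphic. By the maximum principle it is rapidly decreasing on smaller tubes. This quotient is the transform of $X$, and shifting the contour in the inversion formula gives $X=O(\e^{-(12-\epsilon)r})$.
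\end{proof}

\section{Approximate Solutions}

We now superpose the waves. Put $r_1=2r_0+10$. For a segment $a$ ending in $\{r\geqslant r_0\}$, let $\chi_a$ be a fixed smooth function of $M+\varrho-r_1-|a|$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

If $\chi_a\neq0$, then $a$ does not enter $\{r\leqslant r_0\}$ again after leaving it. Otherwise, by Lemma~\ref{Flat_lem}(i), it would do so at a time at least $M-r_0$, and its endpoint would have $r\leqslant|a|-M+2r_0<\varrho$. So these segments vary smoothly with their endpoint, and
\[B^\flat=\sum_a\chi_aB_a\]
is smooth. The sum has boundedly many terms and vanishes for $r\geqslant3M/2$. Where $0<\chi_a<1$ we have $B_a\lesssim\e^{-4M-4\varrho}$. Hence $(\Delta-16)B^\flat\lesssim\e^{-4M-4\varrho}$.

\begin{lemma}\label{Barrier_lem}
Let $X$ be off-diagonal on $\{r_0\leqslant r\leqslant2M\}$, with $X\lesssim\delta$ and $(\Delta-16)X\lesssim\delta\e^{-4\varrho}$. Then $X\lesssim\delta\e^{-4\varrho}$ on $\{r_0\leqslant r\leqslant3M/2\}$.
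\end{lemma}
\begin{proof}
Consider the Euclidean disc of radius $\varrho(x)-r_0$ about a point $x$, with radial coordinate $t$. On it $\e^{-4\varrho}\leqslant c\,\e^{-4\varrho(x)}\e^{4t}$. The function $V=I_0((4-M^{-1})t)$ satisfies $\e^{4t}\lesssim V$ and $\e^{4t}\lesssim(16-\Delta)V$. By the maximum principle, $X\lesssim\delta\e^{-4\varrho(x)}V$ on the disc. Now evaluate at $x$.
\end{proof}

\begin{proposition}\label{App_prop}
On $\{M/2-2\leqslant r\leqslant2M\}$, up to errors $\tO(\e^{-6M})$,
\[B=B^\flat,\qquad \Psi^\perp=\partial B,\qquad Y=\tr(B^2)N+2NB .\]
\end{proposition}
\begin{proof}
The last two formulas follow from \eqref{Nstar_eq}, \eqref{Psi_eq} and Lemma~\ref{eta_lem}. For the first, let $a_0$ be the shortest segment on $\{r<M/2\}$. Every other segment has length at least $M-r$. Put $B^{\app}=B^\flat+\chi(B^{\md}-B_{a_0})$. By Proposition~\ref{Model_prop},
\begin{equation}\label{App_eq}
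\begin{gathered}
B^{\app}-B^{\md}\lesssim\e^{-4M+4r}\quad\text{for }r<M/2,\\
(\Delta-16)B^{\app}=\chi\,\mathcal{Q}(B^{\md},0)+\tO(\e^{-4M-4\varrho}).
\end{gathered}
\end{equation}
Consider the statement
\[(*_m)\qquad B-B^{\app}\lesssim\e^{-mM-4\varrho}\quad\text{on }\{r_0\leqslant r\leqslant2M\}.\]
Lemma~\ref{eta_lem} gives $(*_0)$. We show that $(*_m)$, for $0\leqslant m<4$, implies $(*_{m'})$ with $m'=(m+4)/2$. Iterating gives $(*_m)$ for every $m<4$, which is $(*_4)$ and proves the proposition.

Put $R=(4-m)M/8-2$. On $\{r=R\}$, $(*_m)$ and \eqref{App_eq} give $B-B^{\md}\lesssim\e^{-m'M}$. By \eqref{eta_eq} and Lemma~\ref{eta_lem}, the same bound holds for $\dd(f-f^{\md})$, and hence for the odd function $f-f^{\md}$. So $H-H^{\md}\lesssim\e^{-m'M}$ on these circles.

For two harmonic metrics, $\tr((H^{\md})^{-1}H)-2$ is subharmonic \cite[Lem.~3.1]{Sim88}. It is bounded near the poles by (H3). Where $r\geqslant r_0$ it is comparable to $|H-H^{\md}|^2$. The maximum principle gives $H-H^{\md}\lesssim\e^{-m'M}$ on $\{r_0\leqslant r\leqslant R\}$. Using $(*_m)$ for $r\geqslant R$, we obtain
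\[B-B^{\app}\lesssim\e^{-m'M}\ \text{ for }r\leqslant2M,\qquad B-B^{\md}\lesssim\e^{-m'M+4r}\ \text{ for }r<M/2 .\]
Now \eqref{B_eq}, \eqref{Lip_eq} and \eqref{App_eq} yield $(\Delta-16)(B-B^{\app})\lesssim\e^{-m'M-4\varrho}$. For $r\geqslant M/2-2$ we use here only that the cubic terms are $\lesssim\e^{-6M}$. Lemma~\ref{Barrier_lem} gives $(*_{m'})$ for $r\leqslant3M/2$. For larger $r$ we have $B^{\app}=0$ and $B\lesssim\e^{-6M}$.
\end{proof}

\section{Linear Analysis}

Fix $\mu=\nu+\tau$ with $\|\mu\|=1$, and let $s$ be the harmonic representative of $v_\mu$. The primitives $F,G$ are defined on all of $\{r<M/2\}$.

\begin{lemma}\label{Rep_lem}
The form $\mu N+\Dd\big(\chi(-F\Psi_w+GY)\big)$ is smooth on $C\setminus S$, lies in $L^2$, and is congruent to $v_\mu$ modulo $\mathcal{E}$. It solves \eqref{Harm_eq} where $\chi=1$.
\end{lemma}
\begin{proof}
The vector field $F\partial_w=V(z)\partial_z$ is holomorphic on the discs in $C$, and vanishes at the parabolic points. So $FN$, its contraction with $\varphi$, is holomorphic, bounded and $\Dd$-closed. In the same way $GN^*=(\bar GN)^*$ is smooth, bounded and $\Dp$-closed. By \eqref{Hit_eq}, where $\chi=1$ the form equals
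\[\Dp(FN)+\Dd(GN^*).\]
It therefore solves \eqref{Harm_eq} there, and it is in $L^2$ by Lemma~\ref{Cut_lem}.

Its difference from \eqref{vmu_eq} is $\Dd$ of a section, which we examine at each special point. Near a zero the section is $-F\Psi_w-\frac12\nu_w\Theta+GN^*$. In the frame \eqref{Normal_eq}, $\Psi$ is a smooth form minus $\Theta\,\dd z/4z$, and $\nu_w=V'+V/2z$. The poles cancel, so the section is smooth. Near a parabolic point $V=O(z)$. By Lemma~\ref{Hol_lem}, the section then has the form required in Lemma~\ref{Cut_lem}.
\end{proof}

\begin{lemma}\label{Poinc_lem}
If $X$ has compact support in $C\setminus S$, then $\|r^{-2}X\|_{L^2(r\geqslant r_0)}\leqslant c\|\Dd X\|$.
\end{lemma}
\begin{proof}
Since $\|\Dp X\|=\|\Dd X\|$, this norm controls $\|\nabla_hX\|$ and $\|[\varphi,X]\|$. Write $X=gN+X^\perp$. On $\{r\geqslant r_0\}$, both $N$ and $\nabla_hN$ are bounded, and
\[X^\perp=\tfrac12N[N,X],\qquad 2\,\dd g=\tr(N\nabla_hX)+\tr(\nabla_hN\cdot X^\perp).\]
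So $X^\perp$ and $\dd g$ are controlled in $L^2$. Since $g$ is odd, the Poincar\'e inequality controls $g$ on $\{r_0\leqslant r\leqslant r_0+1\}$. Along a shortest segment,
\[|g(R)-g(R')|^2\leqslant\log(R/R')\int_{R'}^R|\dd g|^2\,t\,\dd t .\]
Integrate this against $R^{-3}\dd R$, and then over the directions at the cone points.
\end{proof}

For a segment $a$, let $F_a,G_a$ be the continuations of $F,G$ along $a$. On $\{M/2-2\leqslant r\leqslant2M\}$ we write $X\equiv X'$ if $X-X'=\tO(\e^{-4M})N+\tO(\e^{-6M})$.

\begin{proposition}\label{Lin_prop}
On $\{M/2-2\leqslant r\leqslant3M/2\}$,
\begin{equation}\label{s_eq}
\begin{aligned}
s_w&\equiv\nu_wN+\sum_a\chi_a\big(-2F_aN\partial_wB_a+4G_aB_a\big),\\
s_\bw&\equiv\tau_\bw N^*+\sum_a\chi_a\big(-4F_aB_a+2G_aN\partial_\bw B_a\big).
\end{aligned}
\end{equation}
Moreover $\|s-\mu N\|_{L^2(r\geqslant3M/2)}\lesssim\e^{-4M}$. Both statements also hold for $Js$, with $(\nu,\tau)$ replaced by $(\bar\tau,-\bar\nu)$.
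\end{proposition}
\begin{proof}
Put $L_aX=-F_a\partial_wX+2G_aNX$, and define
\begin{gather*}
\beta^\flat=\sum_a\chi_aL_aB_a,\qquad \beta'=\sum_{a\neq a_0}\chi_a(L_a-L_{a_0})B_a\quad\text{for }r<M/2,\\
\beta=\chi\big(-F\Psi_w+GY+\chi_{\mathrm{in}}\beta'\big)+(1-\chi)\beta^\flat,\qquad s_0=\mu N+\Dd\beta .
\end{gather*}
By Lemma~\ref{Rep_lem}, $s-s_0\in\mathcal{E}$, and $\mathcal{P}(s_0)=0$ for $r\leqslant r_0$.

\emph{The error of $s_0$.} For $X=gN+X^\perp$, a direct computation gives
\begin{equation}\label{P_eq}
\begin{aligned}
\mathcal{P}(\mu N+\Dd X)={}&\tfrac14(\Delta g)N+\tfrac14(\Delta-16)X^\perp+(\tau_\bw+\partial_\bw g)[\Psi_w,N]-\nu_w[Y,N]\\
&+[\Psi_w,\partial_\bw X^\perp]-[Y,2NX^\perp].
\end{aligned}
\end{equation}
Let $|X^\perp|_1$ be the norm of the $1$-jet. By Lemma~\ref{eta_lem}, the second line has diagonal part $\lesssim\e^{-4r}|X^\perp|_1$ and off-diagonal part $\lesssim\e^{-8\varrho}|X^\perp|_1$. We claim that
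\begin{equation}\label{Defect_eq}
\mathcal{P}(s_0)=\tO(\e^{-4M})N+\tO(\e^{-4M-4\varrho})\quad\text{on }\{r_0\leqslant r\leqslant2M\}.
\end{equation}

For $r\leqslant M/2-2$ we have $\mathcal{P}(s_0)=\mathcal{P}(\Dd(\chi_{\mathrm{in}}\beta'))$. The functions $F_a-F_{a_0}$ and $G_a-G_{a_0}$ are locally constant, so $\Delta-16$ annihilates $(L_a-L_{a_0})B_a$. Hence $\beta'\lesssim\e^{-4M+4r}$ and $(\Delta-16)(\chi_{\mathrm{in}}\beta')\lesssim\e^{-4M-4r}$. Now apply \eqref{P_eq} with $\mu=0$.

For $r\geqslant M/2-2$, Proposition~\ref{App_prop} gives $-F\Psi_w+GY\equiv\sum_a\chi_aL_{a_0}B_a$ on the support of $\chi$. So $\beta\equiv\beta^\flat$. The same proposition gives
\[\tau_\bw[\Psi_w,N]-\nu_w[Y,N]\equiv-2\tau_\bw N\partial_wB^\flat+4\nu_wB^\flat .\]
On the other hand, $\frac14(\Delta-16)L_aB_a=2\tau_\bw N\partial_wB_a-4\nu_wB_a$. These terms cancel in \eqref{P_eq}, which proves \eqref{Defect_eq}.

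For $r\geqslant3M/2$ we have $\beta=0$, and Lemma~\ref{Decay_lem} gives $|\mathcal{P}(s_0)|\leqslant cr^{1/2}\e^{-4r}$. Altogether, $\|r^2\mathcal{P}(s_0)\|_{L^2}\lesssim\e^{-4M}$.

\emph{The correction.} Write $s-s_0=\lim\Dd X_n$, with $X_n$ compactly supported. Since $s\perp\mathcal{E}$, Lemma~\ref{Poinc_lem} gives
\[\|s-s_0\|^2=-\lim\langle\Dd X_n,s_0\rangle=\lim\int_C\langle X_n,\mathcal{P}(s_0)\rangle\,\dd A\lesssim\e^{-4M}\|s-s_0\| .\]
Thus $\|s-s_0\|\lesssim\e^{-4M}$, which proves the statement for $r\geqslant3M/2$. By the same lemma, $X_n$ converges on $\{r\geqslant r_0\}$ to a section $X$ with $\|r^{-2}X\|_{L^2}\lesssim\e^{-4M}$. It solves $\mathcal{P}(\Dd X)=-\mathcal{P}(s_0)$. By elliptic estimates, $X\lesssim\e^{-4M}$ on $\{r_0+1\leqslant r\leqslant2M\}$.

The off-diagonal part of \eqref{P_eq} now gives $(\Delta-16)X^\perp\lesssim\e^{-4M-4\varrho}$. By Lemma~\ref{Barrier_lem}, with $r_0+1$ for $r_0$, we get $X\equiv0$ on $\{M/2-2\leqslant r\leqslant3M/2\}$. There $s\equiv\mu N+\Dd\beta^\flat$. This is \eqref{s_eq}, because $N^*\equiv N+2NB^\flat$.

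Finally, take adjoints in \eqref{s_eq}. For an off-diagonal term of size $\tO(\e^{-2M})$, the adjoints for $h$ and $h_\infty$ are equivalent under $\equiv$. The result is \eqref{s_eq} for $Js$, with $(F_a,G_a)$ replaced by $(\bar G_a,-\bar F_a)$. The $L^2$ statement for $Js$ follows from that for $s$ and Lemma~\ref{Decay_lem}.
\end{proof}

\section{Asymptotic Metric}

\subsection{An exact formula}
For a harmonic form $s'$ and an odd holomorphic form $\xi$, define
\[\mathsf{j}(s')=\tfrac12\tr(\Psi_ws'_w)\,\dd w-\tfrac12\tr(Ys'_\bw)\,\dd\bw,\qquad \mathcal{R}(\xi,s')=\frac{\ii}{2}\int_\Sigma\xi^\circ\wedge\mathsf{j}(s').\]

\begin{proposition}\label{Exact_prop}
We have $\nu(s)=\nu$ and $\langle\tau-\tau(s),\bar\xi\rangle=\mathcal{R}(\xi,s)$ for all $\xi$. Moreover,
\begin{equation}\label{Exact_eq}
\gL(v_\mu)-\gs(v_\mu)=-\re\big(\mathcal{R}(\nu,Js)+\mathcal{R}(\bar\tau,s)\big).
\end{equation}
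\end{proposition}
\begin{proof}
By Lemma~\ref{Rep_lem} and \eqref{Hit_eq}, $v_\xi$ is congruent modulo $\mathcal{E}$ to
\[\xi N-\Dd(\chi F^\xi\Psi_w)=\Dp(\chi F^\xi N)+(\xi^\circ)^{1,0}N+(\xi^\circ)^{0,1}\Psi_w .\]
The first term on the right pairs to zero with a harmonic $s'$, by Lemma~\ref{Cut_lem}. Therefore
\begin{equation}\label{Pair_eq}
\Omega(v_\xi,s')=\frac{\ii}{2}\int_\Sigma\xi^\circ\wedge\big(\tau(s')+\mathsf{j}(s')\big)=\langle\tau(s'),\bar\xi\rangle+\mathcal{R}(\xi,s').
\end{equation}
We have $\Omega(v_{\mu'},s)=\Omega(v_{\mu'},v_\mu)$ for all $\mu'$. With Lemma~\ref{Symp_lem} and \eqref{Pair_eq}, this gives the first two claims. Applying the same two results to $Js$, we find
\[\|s\|^2=-\Omega(v_\nu,Js)-\Omega(v_\tau,Js)=\|\nu\|^2-\mathcal{R}(\nu,Js)+\langle\tau,\tau(s)\rangle .\]
The last term equals $\|\tau\|^2-\overline{\mathcal{R}(\bar\tau,s)}$.
\end{proof}

\subsection{Summing over saddle connections}
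Put $L=2M-2r_1$. For each unordered pair $\{a,b\}$ of segments with a common endpoint, with $a=b$ allowed, we shall have an odd form $\omega_{ab}$. It will be a linear combination of forms $\omega(X_a,X_b)$ and $\omega(X_b,X_a)$, where $X_a$ is one of $B_a$, $NB_a$, $\partial_wB_a$, and likewise for $b$. The coefficients will be locally constant and $\lesssim1$. Thus $\omega_{ab}$ is closed, and $\omega_{ab}\lesssim\e^{-4(|a|+|b|)}$.

For an oriented saddle connection $e$, let $a$ and $b$ be its first and second halves. The formula for $\omega_{ab}$ defines a closed form $\omega_e$ on the developed plane minus the sources. Let $\oint\omega_e$ be its counterclockwise circulation around the sources of $a$.

\begin{lemma}\label{Flux_lem}
For an odd harmonic form $\xi$ of norm $1$,
\[\int_C\xi^\circ\wedge\sum_{\{a,b\}}\chi_a\chi_b\,\omega_{ab}=\sum_{|e|<L}\Big(\int_e\xi\Big)\oint\omega_e+\tO(\e^{-8M}).\]
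Each saddle connection is counted once, and $\int_e\xi=F^\xi_a-F^\xi_b$ is the integral between the branch points at its ends.
\end{lemma}
\begin{proof}
Pairs with $|a|+|b|\geqslant L$ contribute $\tO(\e^{-8M})$. For the other pairs, $\chi_a\chi_b=1$ on the support of $\xi^\circ$.

The pairs with $a=b$ are parametrized by discs of radius $L/2$ in the tangent cones. There $\xi^\circ=\dd\phi$, where $\phi\lesssim1$ is odd and vanishes near the apex. By Stokes' theorem they contribute a boundary term $\tO(\e^{-4L})$.

Let $a\neq b$, and develop the two segments from their common endpoint. Sweep out the triangle they span, starting from that vertex. We never come within $r_0$ of a third cone point. Otherwise that point would be joined to the origins of $a$ and $b$ by paths of total length less than $L+2r_0<2M$, contrary to Lemma~\ref{Flat_lem}(i). So the third side is a saddle connection $e$ with $|e|<L$.

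Conversely, let such an $e$ develop to $[0,w_e]$. By the same argument, the development extends to the ellipse $|w|+|w-w_e|<L$, slit along the two rays behind its foci. Remove the discs $U_1,U_2$ of radius $M/2-2$ about the foci. These contain the slits, because $|e|\geqslant M$. The remaining regions, one for each $e$, parametrize all the pairs $a\ne b$ that contribute to the integral.

On such a region $\xi^\circ=\dd\phi$, where $\phi\lesssim1$ equals $0$ on $\partial U_1$ and $\int_e\xi$ on $\partial U_2$. On and outside the ellipse, away from $U_1\cup U_2$, we have $\omega_e\lesssim\e^{-4L}$. Stokes' theorem gives
\[\int\dd\phi\wedge\omega_e=-\Big(\int_e\xi\Big)\oint_{\partial U_2}\omega_e+\tO(\e^{-4L}).\]
Since $\omega_e$ decays at infinity, its circulations around $U_1$ and $U_2$ are opposite.
\end{proof}

In the rest of this subsection, $\sum_\gamma$ runs over the charges of saddle connections shorter than $L$. The Bessel functions $K_0$ and $K_1=-K_0'$ are evaluated at $4|w_\gamma|$. Put $A_\gamma=\int_\gamma\nu$ and $T_\gamma=\int_\gamma\tau$. Let $\xi_\gamma$ be the odd holomorphic form with $\langle\xi,\xi_\gamma\rangle=\int_\gamma\xi$ for all odd holomorphic $\xi$. For three such forms define
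\[\fc(\xi_1,\xi_2,\xi_3)=\sum\Res\frac{F^{\xi_1}\xi_2\xi_3}{\lambda},\]
where the sum is over the points of $\Sigma$ above the zeros of $q$. At these points $\lambda$ has a double zero, so each residue is a product of leading coefficients. Hence $\fc$ is symmetric. The form $\xi_2\xi_3/\lambda$ has no other poles. Stokes' theorem and integration over the circles $\{r=M/4\}$ give
\begin{equation}\label{Cubic_eq}
\int_\Sigma\xi_1^\circ\wedge\frac{\xi_2\xi_3}{\lambda}=2\pi\ii\,\fc(\xi_1,\xi_2,\xi_3),\qquad |\fc(\xi_1,\xi_2,\xi_3)|\leqslant\frac{c}{M}\|\xi_1\|\|\xi_2\|\|\xi_3\| .
\end{equation}

\begin{proposition}\label{Sum_prop}
For $\|\mu\|=1$ we have $\gL(v_\mu)-\gs(v_\mu)=\sum_\gamma Q_\gamma+\tO(\e^{-8M})$, where
\begin{equation}\label{Q_eq}
\begin{aligned}
Q_\gamma={}&\frac4\pi K_0\cos\theta_\gamma\,\big(|T_\gamma|^2-|A_\gamma|^2\big)-\frac8\pi K_1\sin\theta_\gamma\,\im\frac{\bar w_\gamma A_\gamma\bar T_\gamma}{|w_\gamma|}\\
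&+4K_0\sin\theta_\gamma\,\im\fc(\nu,\bar\tau,\xi_\gamma).
\end{aligned}
\end{equation}
\end{proposition}
\begin{proof}
We have $\tr(\Theta_1\Theta_2)=2\cos\theta_\gamma$ and $\tr(N\Theta_1\Theta_2)=2\ii\sin\theta_\gamma$. By \eqref{Circ_eq}, a charge $\gamma$ contributes the following circulations around the sources of $a$:
\begin{equation}\label{Table_eq}
\begin{gathered}
\oint\omega(B_a,B_b)=-\oint\omega(B_b,B_a)=-\frac{2\ii}{\pi}K_0\cos\theta_\gamma,\\
\oint\omega(NB_a,B_b)=\oint\omega(NB_b,B_a)=\frac2\pi K_0\sin\theta_\gamma,\\
\oint\omega(NB_a,\partial_wB_b)=\frac4\pi\,\frac{\bar w_\gamma}{|w_\gamma|}K_1\sin\theta_\gamma .
\end{gathered}
\end{equation}
Below, errors in one-forms are measured in $L^2(\{r\geqslant M/2-2\})$.

We first compute $\eta$. By \eqref{eta_eq} and Proposition~\ref{App_prop}, $\mathsf{k}=\frac12\omega(NB^\flat,B^\flat)+\tO(\e^{-8M})$. Apply \eqref{Period_eq} to $\bar\xi$, with $\xi$ holomorphic of norm $1$. An integral over $\Sigma$ is twice the integral over $C$, so Lemma~\ref{Flux_lem} and \eqref{Table_eq} give
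\[\int_\Sigma\bar\xi\wedge\eta=\frac4\pi\sum_\gamma K_0\sin\theta_\gamma\int_\gamma\bar\xi+\tO(\e^{-8M}).\]
Equivalently,
\begin{equation}\label{etaLead_eq}
\eta=-\frac{2\ii}{\pi}\sum_\gamma K_0\sin\theta_\gamma\;\xi_\gamma+\tO(\e^{-8M}).
\end{equation}

Next we compute $\mathsf{j}(s)$. The diagonal part of $\Psi$ contributes exactly $\nu(s)\eta/\lambda$. Insert Propositions~\ref{App_prop} and \ref{Lin_prop} into the rest. The diagonal errors $\tO(\e^{-4M})N$ meet only $\tr(YN)\lesssim\e^{-4M}$, and the errors $\tO(\e^{-6M})$ meet factors $\lesssim\e^{-2M}$. The region $\{r\geqslant3M/2\}$ contributes $\tO(\e^{-10M})$. Summing over ordered pairs, we obtain
\begin{align*}
\mathsf{j}(s)=\frac{\nu(s)\eta}{\lambda}+\sum_{a,b}\chi_a\chi_b\Big(&\tau\tr(B_aB_b)+F_b\,\omega(NB_a,\partial_wB_b)\\
&+2G_b\,\omega(B_a,B_b)\Big)+\tO(\e^{-8M}).
\end{align*}
The form
\[\omega(NB_a,\partial_wB_b)=\tr(N\partial_wB_a\,\partial_wB_b)\,\dd w+4\tr(NB_aB_b)\,\dd\bw\]
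is antisymmetric in $a,b$. Using this and \eqref{Circ_eq}, we can rewrite the sum, up to $\tO(\e^{-8M})$, as
\[\dd\Big(\sum_{a,b}\chi_a\chi_bG_b\tr(B_aB_b)\Big)+\sum_{\{a,b\}}\chi_a\chi_b\,\omega_{ab},\]
where
\[\omega_{ab}=(F_b-F_a)\,\omega(NB_a,\partial_wB_b)+(G_b-G_a)\big(\omega(B_a,B_b)-\omega(B_b,B_a)\big).\]
The exact term pairs to zero with $\xi^\circ$. Along a charge, $F_b-F_a=-A_\gamma$ and $G_b-G_a=-T_\gamma$. Lemma~\ref{Flux_lem}, \eqref{Cubic_eq} and \eqref{Table_eq} give, for $\|\xi\|\leqslant1$,
\begin{align*}
\mathcal{R}(\xi,s)={}&-\frac4\pi\sum_\gamma\Big(\int_\gamma\xi\Big)\Big(T_\gamma K_0\cos\theta_\gamma+\ii A_\gamma\frac{\bar w_\gamma}{|w_\gamma|}K_1\sin\theta_\gamma\Big)\\
&-\pi\fc(\xi,\nu(s),\eta)+\tO(\e^{-8M}).
\end{align*}
In particular $\|\tau(s)-\tau\|\lesssim\e^{-4M}$, by Proposition~\ref{Exact_prop}.

The same formula holds for $Js$, with $(A_\gamma,T_\gamma)$ replaced by $(\bar T_\gamma,-\bar A_\gamma)$. In its cubic term we may replace $\nu(Js)=\overline{\tau(s)}$ by $\bar\tau$, at a cost $\tO(\e^{-8M})$. Substituting into \eqref{Exact_eq} gives the first line of \eqref{Q_eq}, together with $2\pi\re\fc(\nu,\bar\tau,\eta)$. By \eqref{etaLead_eq}, this last term gives the second line.
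\end{proof}

Up to normalization, $2\pi\re\fc(\nu,\bar\tau,\eta)$ is the auxiliary product of \cite{Moc24}. Lemma~\ref{eta_lem} shows that it decays at the rate asked for there.

\subsection{Comparing $\gL$ and $\gs$}

\begin{lemma}\label{Hess_lem}
We have $Q_\gamma=\partial\bar\partial\mathcal{K}_\gamma(v_\mu,\bar v_\mu)$.
\end{lemma}
\begin{proof}
Take a holomorphic curve in $\M'$ with parameter $t$, and write its velocity as $v_{\nu+\tau}$ at each point. The period $w_\gamma$ is holomorphic, and $\partial_tw_\gamma=A_\gamma$. The change in the holonomy of $\nabla_\infty$ is given by $\mathbf{a}N$, where $\mathbf{a}\in H^1(\Sigma,\ii\mathbb{R})$ is an odd class with $\partial_t\mathbf{a}=[\tau]$ and $\partial_{\bar t}\mathbf{a}=-[\bar\tau]$. This multiplies $\Theta_1\Theta_2$ by $\exp(-2N\int_\gamma\mathbf{a})$. Hence $\theta_\gamma$ changes by $2\ii\int_\gamma\mathbf{a}$, and $\partial_t\theta_\gamma=2\ii T_\gamma$.

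Let $\xi$ be a holomorphic family of odd holomorphic forms, and let $\dot\xi$ be its derivative at a fixed point of $C$. Near a moving zero $z_0(t)$, differentiate $\xi$ and $\lambda$ in terms of $(z-z_0(t))^{1/2}$. This shows that $\dot\xi+\nu\xi/\lambda$ is holomorphic. The cup product of $\xi$ with $\partial_{\bar t}\mathbf{a}$ vanishes identically. Differentiating it and using \eqref{Cubic_eq}, we get
\[\int_\Sigma\xi\wedge\partial_t\partial_{\bar t}\mathbf{a}=\int_\Sigma\dot\xi\wedge\bar\tau^\circ=2\pi\ii\,\fc(\nu,\bar\tau,\xi).\]
Write $\partial_t\partial_{\bar t}\mathbf{a}=[\tau'-\bar\tau']$, with $\tau'$ antiholomorphic. Then
\[\int_\gamma\tau'=\frac{\ii}{2}\int_\Sigma\xi_\gamma\wedge\tau'=-\pi\fc(\nu,\bar\tau,\xi_\gamma),\qquad\text{so}\qquad \partial_t\partial_{\bar t}\theta_\gamma=4\pi\im\fc(\nu,\bar\tau,\xi_\gamma).\]
Finally, $\partial_tK_0=-2K_1A_\gamma\bar w_\gamma/|w_\gamma|$ and $\partial_t\partial_{\bar t}K_0=4K_0|A_\gamma|^2$. The product rule gives \eqref{Q_eq}.
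\end{proof}

\begin{proof}[Proof of Theorems~\ref{Main_thm} and \ref{Lead_thm}]
Let $\|\mu\|=1$ and $\gamma\in\Gamma_\kappa$. Consider the part of its saddle connection at distance at least $M/4$ from the ends. By Lemma~\ref{Flat_lem}(i), $r\geqslant\min(M/4,(2-\kappa)M/2)$ there. By Lemma~\ref{Flat_lem}(ii), a holomorphic form $\xi$ then satisfies $|\xi_w|\leqslant c_\kappa\|\xi\|/M$ there. Likewise $|F^\xi|\leqslant c\|\xi\|$ on $\{r=M/4\}$. Hence $\|\xi_\gamma\|\leqslant c_\kappa$. With \eqref{Cubic_eq} and the asymptotics of $K_0,K_1$, this gives
\begin{equation}\label{Qbd_eq}
|Q_\gamma|\leqslant c_\kappa M^{-1/2}\e^{-4|w_\gamma|}.
\end{equation}
Also, $|w_\gamma|$ differs from the length of the saddle connection by at most $r_0$. The number of charges is bounded by Lemma~\ref{Flat_lem}(iii).

Choose $\kappa<\kappa'<2$, and apply Proposition~\ref{Sum_prop}. By \eqref{Qbd_eq} for $\kappa'$, the charges in $\Gamma_{\kappa'}\setminus\Gamma_\kappa$ contribute at most $c_{\kappa'}\e^{-4\kappa M}$. The longer charges and the error term are $\lesssim\e^{-4\kappa'M}$. With Lemma~\ref{Hess_lem}, this proves Theorem~\ref{Lead_thm}. Theorem~\ref{Main_thm} follows from the case $\kappa=3/2$ and \eqref{Qbd_eq}.
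\end{proof}

\begin{remark}
We may also leave some weakly parabolic points unfolded, and treat them throughout as we treated the points of $I$. The saddle connections around them then count towards $M$, and the constants do not depend on their residues. In this form the theorems apply to the rays $(E,t\varphi)$ of \cite{FMSW}, along which the residues grow.
\end{remark}

\subsection{Curves in $\M$ and optimality}\label{opt_subsec}
Let $C=\mathbb{C}P^1$ and $n=\deg D$. The curves of \cite[Sec.~3.2]{CL} have $0\in I_u$ and
\[q_t=q_{\mathrm{sing}}-\frac{\sum_{b=0}^{n-4}f_b(t)\nu_bz^b}{\prod_{x\in S}(z-x)^{m_x}}\,\dd z^2 .\]
Here $q_{\mathrm{sing}}$ is fixed, $\nu_{n-4}\neq0$, $f_{n-4}(t)=t$, and $f_b(t)=o(t^{(m_0+b)/(m_0+n-4)})$ for $b<n-4$. Put
\[\sigma_0=\frac{m_0-1}{m_0+n-4},\qquad \sigma_x=\begin{cases}(m_x-1)/m_x,&x\in I_u\setminus\{0\},\\ (2m_x-3)/(2m_x-2),&x\in I_t,\\ 1/2,&x\in P,\end{cases}\]
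and let $\sigma=\min_{x\in S}\sigma_x$.

\begin{proof}[Proof of Corollary~\ref{Curve_cor}]
By Theorem~\ref{Main_thm}, it suffices to show that $M\geqslant c't^\sigma$. By \cite[Lem.~3.2]{CL}, one zero of $q_t$ tends to each point of $P_w$, and the other zeros cluster at the points $x\in I$. The cluster at $x$ has $j(x)$ zeros, at scale $t^{-1/j(x)}$. Here $j(0)=m_0+n-4$, $j(x)=m_x$ for other $x\in I_u$, and $j(x)=m_x-1$ on $I_t$.

After the substitution $z-x=t^{-1/j(x)}y$, the differential $t^{-2\sigma_x}q_t$ converges locally uniformly on $\mathbb{C}^*$ to a differential with $j(x)$ simple zeros. So each zero of the cluster is the apex of an embedded cone of radius $c't^{\sigma_x}$.

Let $x\in P$, and fix a small disc $U$ about it. On $U\setminus\{x\}$, the differential $q_t/t$ converges to one with a simple pole at $x$ and no zeros. So a fixed annulus in $U$ around $x$ has width and girth at least $c't^{1/2}$.

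If $x\in P_w$, the closed geodesics of its cylinder have fixed length, so they stay in $U$. The boundary of the cylinder therefore consists of loops at the only zero in $U$. By the Gauss--Bonnet theorem each such loop surrounds $x$. The loops are thus nested, and only the innermost one can bound the cylinder. So the fold is defined.

For every $x\in P$, the disc now contains a single cone point of $\widehat C$. By Gauss--Bonnet again, a saddle connection starting there cannot stay in the disc, and so it crosses the annulus. Hence $M\geqslant c't^\sigma$.

If $n=4$, the Hitchin base is $\{q_{\mathrm{sing}}-t\prod(z-x)^{-m_x}\dd z^2:t\in\mathbb{C}\}$. The argument is then uniform in $\arg t$, it does not need an untwisted pole, and all $\sigma_x\geqslant1/2$.
\end{proof}

We end with two cases in which the rate of Theorem~\ref{Main_thm} is attained.

First let $D=0$. On the Hitchin section, the involutions $\Theta$ at the zeros extend to one global parallel section, so every $\theta_\gamma$ vanishes. For vectors tangent to the section, Theorem~\ref{Lead_thm} becomes
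\[\gL(v_\nu)=\|\nu\|^2-\frac4\pi\sum_{\gamma\in\Gamma_\kappa}K_0(4|w_\gamma|)\Big|\int_\gamma\nu\Big|^2+O(\e^{-4\kappa M})\|\nu\|^2 .\]
All the terms of the sum have the same sign. For $\nu=\lambda$, the relative difference along a ray is therefore comparable to $M^{-1/2}\e^{-4M}$.

Second, take one twisted pole of order four on $\mathbb{C}P^1$, with $q=(y^3+t)\,\dd y^2$. The flat plane is nonpositively curved, so there are no geodesic loops, and two zeros are joined by at most one saddle connection. By symmetry there are exactly three saddle connections, all of length $M$. The curve $\Sigma$ is the hexagonal torus for every $t$, so $|T_\gamma|/\|\tau\|$ is a positive constant. For a vertical vector $v$ we obtain, with a constant $c_0>0$,
\[\frac{\gL(v)}{\gs(v)}=1+c_0K_0(4M)\sum_\gamma\cos\theta_\gamma+O(\e^{-6M}).\]
The closed lifts of the three saddle connections are the three nonzero classes of $H_1(\Sigma,\mathbb{Z}/2)$. So the functions $\cos\theta_\gamma$ are nonzero and mutually orthogonal on the Hitchin fiber. The maximum of the relative difference over the fiber is therefore comparable to $M^{-1/2}\e^{-4M}$.

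\end{document}
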